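# Quantum diffusion in the Anderson model up to stretched-exponential times

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the Anderson model on $\mathbb Z^d$, $d\ge2$, with small coupling $\lambda$ and any i.i.d. subgaussian potential. For every $\alpha<1/4$ we prove that the position distribution has the predicted diffusive limit at all times beyond the kinetic scale and up to $\exp(\lambda^{-\alpha})$. The limit holds in probability, without time averaging. We also prove that bulk eigenfunctions extend over distances at least $\exp(\lambda^{-\alpha})$. The previous bounds on the diffusive time range, and on the two-dimensional localization length, were powers of $1/\lambda$. Finally, for potentials with an independent Cauchy summand, we prove a diffusive upper bound for all times and all disorder strengths.

## 1. Introduction

Let $H=\Delta+\lambda V$ on $\ell^2(\mathbb Z^d)$, where $\Delta$ is the adjacency operator, with symbol $\omega(p)=2\sum_j\cos p_j$. Except in Theorem 3, we take $d\ge2$ and assume that the $V_x$ are i.i.d. with
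$$\mathbb EV_x=0,\qquad \mathbb EV_x^2=1,\qquad \mathbb Ee^{cV_x^2}<\infty\ \text{ for some }c>0.\tag{1}$$
This includes the Gaussian, uniform and Bernoulli laws. With $dp$ normalized Haar measure, put
$$\rho(E)=\int\delta(\omega-E)\,dp,\qquad D(E)=\frac1{2\pi\rho(E)^2}\int(\partial_1\omega)^2\,\delta(\omega-E)\,dp .$$
Let $\mathcal B=(-2d,2d)\setminus(\{0\}\cup(2d+4\mathbb Z))$, and let $I\subset\mathcal B$ be compact.

A particle is expected to diffuse after the kinetic time $\lambda^{-2}$. For $d\ge3$ it should diffuse forever [12]. For $d=2$ it should diffuse until it reaches a localization length of order $\exp(c\lambda^{-2})$ [1].

### Previous results

- Erdős, Salmhofer and Yau [5] derived the heat equation, in expectation, for $d\ge3$ at times $\lambda^{-2-\kappa}$, with $\kappa$ of order $10^{-4}$.
- Black, Drogin and Hernández [3] proved time-averaged diffusive bounds for Gaussian potentials in $d\ge2$ up to time $\lambda^{-2-\kappa_d}$, up to arbitrarily small losses in the exponent. Here $\kappa_2=2/13$, $\kappa_3=2/9$ and $\kappa_d\le1/2$. Their lower bound $\lambda^{-2-\kappa_d/2}$ on the localization length improved [11, 4]. They left superpolynomial times open.
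- Fu [6] extended the results of [3] to block potentials, on the same time scales.
- Two OpenAI preprints treat the uniform law. They establish an interval of absolutely continuous spectrum for $d\ge3$ [9] and pure point spectrum for $d=2$ [10]. The first explicitly leaves diffusion open.
- For two-dimensional random band matrices of width $W$, Lai and Yang [7] proved the lower bound $\exp(W^{1-\varepsilon})$ on the localization length.

### New results

Fix $0<\alpha<1/4$.

**Theorem 1 (diffusion).** Let $\lambda\to0$.

(a) Suppose $\lambda^2t\to\infty$ and $t\le\exp(\lambda^{-\alpha})$. For every bounded continuous $F$, in probability,
$$\sum_xF\Big(\frac{\lambda x}{\sqrt t}\Big)|e^{-itH}(x,0)|^2\longrightarrow\int\rho(E)\int_{\mathbb R^d}F(y)\frac{e^{-|y|^2/4D(E)}}{(4\pi D(E))^{d/2}}\,dy\,dE .$$

(b) Suppose $E\in I$, $\eta/\lambda^2\to0$ and $\eta\ge\exp(-\lambda^{-\alpha})$. Then the Kubo conductivity obeys the Drude formula:
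$$\eta^2\sum_xx_1^2\,\mathbb E\big|(H-E-i\eta)^{-1}_{0x}\big|^2=(1+o(1))\,\pi\rho(E)D(E)\lambda^{-2}.$$

**Theorem 2 (eigenfunctions).** For small $\lambda$, each of the following holds with probability at least $1-\exp(-\lambda^{-\alpha})$.

(a) On a torus of side $L\in[\lambda^{-3},\exp(\lambda^{-\alpha})]$, every normalized eigenvector with eigenvalue in $I$ satisfies $\|\psi\|_\infty^2\le C\lambda^{-2}L^{-d}$.

(b) On $\mathbb Z^d$, every normalized eigenfunction with eigenvalue in $I$ satisfies
$$\sum_{|x|\le\exp(\lambda^{-\alpha})}|\psi(x)|^2\le\exp(-\lambda^{-\alpha}).$$

Thus the lower bound on the two-dimensional localization length, measured by concentration of mass, rises from $\lambda^{-2-1/13}$ to $\exp(\lambda^{-\alpha})$.

**Theorem 3 (all times).** Let $d\ge1$, $\varepsilon>0$ and $H=\Delta+W+\varepsilon Z$. Here $W$ is i.i.d. with any real law, and $Z$ is an independent i.i.d. standard Cauchy field. For every $t>0$,
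$$\mathbb E\sum_x|x|^2|e^{-itH}(x,0)|^2\le 4dt/\varepsilon .$$

For $W=0$ this is the Lloyd model [8]. Theorem 3 proves the upper-bound half of the quantum diffusion conjecture for these laws. I know of no earlier such bound outside the localized regime.

I do not prove a diffusive lower bound for all times in $d\ge3$, and the exponent $1/4$ falls short of the exponent $2$ predicted in $d=2$.

### Method and credit

We start from a free resolvent with artificial damping and replace the damping by the true potential one site at a time. The squared resolvent entries define an electrical network. Revealing a site acts on it as a star–mesh transformation plus an almost centered error. The final network is therefore an exact reduction of the initial quadratic form plus an approximate matrix martingale.

Trading damping for randomness is the idea behind the resolvent flows of [13, 14]. Fourth powers of resolvent rows are central in [3]. The joint control of these fourth powers, the entrywise square of the resolvent, and the network Laplacian under elimination of "ports" appears in [9]. Here we reveal whole site values in random order, which allows any single-site law, and we stabilize the diagonal by a feedback term. The argument does not use transience, so it covers $d=2$. Lemma 5(b) uses a geometric fact close to the nonresonance lemma of [6]. No theorem from these papers is assumed.

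**Notation.** Constants $c,C$ may depend on $d,I,\alpha$ and the law of $V$, and $\lambda$ is small. We write $X\lesssim Y$ for $X\le|\log\lambda|^CY$, and $X\ll Y$ for $X\le\lambda^cY$. We use the standard Combes–Thomas bound, valid for any real potential and $0<\eta\le1$:
$$|(H-E-i\eta)^{-1}_{xy}|\le C\eta^{-1}e^{-c\eta|x-y|}.$$

## 2. The main estimate and the free resolvent

Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$, $N=L^d$ and $z=E+i\eta$, with
$$\lambda^{-3}\le L\le\exp(\lambda^{-\alpha}),\qquad E\in I,\qquad \lambda^{-2}N^{-1}\le\eta\le\lambda^2.\tag{2}$$
The free resolvent on $\Lambda$ is the periodization of the one on $\mathbb Z^d$. At spectral height of order $\lambda^2$, the sums in this section differ from their $\mathbb Z^d$ versions by $O(e^{-cL^{1/3}})$. This is smaller than every power of $1/L$, and we suppress it.

The density $\rho$ is smooth and positive on $\mathcal B$, so its Stieltjes transform $m_0$ is Lipschitz up to the real axis near $I$. Brouwer's theorem on the disc $|m-m_0(E+i0)|\le\lambda$ gives $m$ such that, on $\Lambda$,
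$$M=(\Delta-\zeta)^{-1},\qquad\zeta=z+\lambda^2m,\qquad M_{xx}=m .$$
Put $\mu=\operatorname{Im}m=\pi\rho(E)+O(\lambda)$, $\gamma=\operatorname{Im}\zeta\asymp\lambda^2$ and $\bar w=\gamma/\mu$. Define
$$\phi(k)=\bar w\sum_xe^{ik\cdot x}|M_{0x}|^2,\qquad \ell(k)=\frac{\gamma(1-\phi(k))}{\eta+\lambda^2\mu(1-\phi(k))}$$
for $k\in[-\pi,\pi)^d$ in the dual torus. Both functions are real and even. Ward's identity gives $\phi(0)=1$, so $0\le\ell\le C$. We also regard $\ell$ as a Fourier multiplier.

**Theorem 4.** Assume (1) and (2). With probability at least $1-\exp(-\lambda^{-\alpha})$, the resolvent $G=(H_\Lambda-z)^{-1}$ satisfies $\max_{x,y}|G_{xy}-M_{xy}|\le\lambda^c$ and, simultaneously for all $f:\Lambda\to\mathbb C$,
$$\frac\eta{2\mu}\sum_{x,y}|G_{xy}|^2|f_x-f_y|^2=(1+O(\lambda^c))\,\langle f,\ell f\rangle.\tag{3}$$

The next lemma contains all the harmonic analysis we need.

**Lemma 5.**

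(a) $\sum_x|M_{0x}|^4\lesssim1$.

(b) $1-\phi(k)\ge c\min(1,|k|^2/\gamma^2)$. If $|k|=o(\gamma)$, then $1-\phi(k)=(1+o(1))\pi\rho D|k|^2/(2\gamma^2)$.

(c) There is $c_0>0$ such that $\bar w\,|\sum_xe^{ik\cdot x}M_{0x}^2|\le1-2c_0$ for all $k$.

*Proof.* (a) First let $d=2$, and write $\epsilon(u)=\operatorname{dist}(u,\{0,\pm4\})$. For $0<|e|<4$, the curve $\omega=e$ is convex, with curvature
$$\frac{4|e|(1-\cos p_1\cos p_2)}{|\nabla\omega|^3}\ge\frac{|e|}{2|\nabla\omega|}.$$
On this curve $|\nabla\omega|^2\ge c\,\epsilon(e)$, and $|\nabla\omega|^2$ is a quadratic function of $\cos p_1$. Each dyadic part $|\nabla\omega|\asymp s$ thus consists of boundedly many arcs on which $|\nabla\omega|$ is monotone.

By van der Corput's lemma, this part contributes at most $Cs^{-1}(|e||x|/s)^{-1/2}$ to $\int e^{ip\cdot x}\delta(\omega-e)\,dp$. Summing over $s$ bounds the integral by $C\epsilon(e)^{-3/4}(1+|x|)^{-1/2}$, a bound that is immediate at $x=0$. Integrating against $|e-u|^{-1}de$ gives, for $\operatorname{Im}u=\gamma$,
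$$|(\Delta_{\mathbb Z^2}-u)^{-1}_{0x}|\lesssim\epsilon(u)^{-3/4}(1+|x|)^{-1/2}.$$
The region $|x|>\gamma^{-2}$ is negligible by Combes–Thomas. So this kernel has $\ell^4$ norm $\lesssim\epsilon(u)^{-3/4}$, which proves (a) for $d=2$.

For $d\ge3$, let $\omega'(p')=2\sum_{j\ge3}\cos p_j$. The Hausdorff–Young inequality in the last $d-2$ variables, followed by Minkowski's inequality, gives
$$\|M_{0\cdot}\|_4\lesssim\Big(\int\epsilon(\zeta-\omega'(p'))^{-1}dp'\Big)^{3/4}\lesssim1 .$$
The last step holds because $E$ and $E\pm4$ are not critical values of $\omega'$.

(b), (c) Let $E'=\operatorname{Re}\zeta$ and $\Sigma=\{|\omega-E'|\le\gamma\}$, a shell of measure $\asymp\gamma$. Consider functions
$$h=h_0\frac{\omega-E'}\gamma+\sum_{j,\pm}h_j^\pm e^{\pm ip_j},$$
and let $|h|_*$ be the Euclidean norm of the coefficients. Clearly $|h|\le C|h|_*$ on $\Sigma$. We claim that the mean of $|h|^2$ on $\Sigma$ is at least $c|h|_*^2$.

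By the coarea formula, $(\omega-E')/\gamma$ is asymptotically uniform on $[-1,1]$ and orthogonal to the other basis functions. By compactness, it suffices to show that the $e^{\pm ip_j}$ are linearly independent on $\{\omega=E\}$. In a vanishing combination, the reflections $p_j\mapsto-p_j$ force the sine coefficients to vanish. The vectors $(\cos p_j)_j$ fill an open piece of an affine hyperplane that misses the origin, because $E\ne0$. Hence the cosine coefficients vanish too, and the claim follows.

Let $g=(\omega-\zeta)^{-1}$, so that $\bar w\int|g|^2=1$. If $1/g'-1/g=h$, then $|g-g'|\ge c|h|/(\gamma(\gamma+|h|_*))$ on $\Sigma$. Therefore
$$\bar w\int|g-g'|^2\,dp\ge c\min(1,|h|_*^2/\gamma^2).\tag{4}$$

For (b), take $g'=g(\cdot+k)$. The left side of (4) is $2(1-\phi(k))$, and $|h|_*\asymp|k|$. When $|k|=o(\gamma)$, it equals $(1+o(1))\bar w\int(k\cdot\nabla\omega)^2|g|^4dp$. The coarea formula and cubic symmetry give the stated asymptotics.

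For (c), take $g'=e^{-i\vartheta}\overline{g(\cdot+k)}$. The left side of (4) is then $2-2\operatorname{Re}(e^{i\vartheta}\bar w\sum_xe^{ik\cdot x}M_{0x}^2)$, and
$$h=e^{i\vartheta}(\omega(\cdot+k)-\bar\zeta)-(\omega-\zeta).$$
This has the required form since $E'\neq0$. If $\cos\vartheta\ge0$, then $\operatorname{Im}(e^{-i\vartheta}h)=\gamma(1+\cos\vartheta)\ge\gamma$ wherever $\omega=E'$. If $\cos\vartheta<0$, comparing constant terms gives $|h_0|=\gamma|\zeta-e^{i\vartheta}\bar\zeta|/|E'|\ge\gamma$. So $|h|_*\ge c\gamma$ for every $\vartheta$, and (4) proves (c). ∎

## 3. Networks, and the proof of Theorem 3

A *port* $i$ is a vertex located at a site of $\Lambda$ and carrying a weight $w_i>0$. A site may have several ports. For a complex symmetric matrix $G$, write $G_{ij}$ for its entry at the sites of $i$ and $j$. Set $T_{ij}=|G_{ij}|^2$ and $\nabla_{ij}f=f_i-f_j$. For real functions on ports define
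$$\mathcal E(f)=\tfrac12\sum_{i,j}w_iw_jT_{ij}(\nabla_{ij}f)^2 .$$
Minimizing over the value at one port $a$ gives the star–mesh identity
$$\min_{f_a}\mathcal E(f)=\tfrac12\sum_{i,j\ne a}w_iw_j(T_{ij}+\kappa_aT_{ia}T_{aj})(\nabla_{ij}f)^2,\qquad\kappa_a=\frac{w_a}{\sum_{j\ne a}w_jT_{aj}} .$$
Adding $u$ to the diagonal of $G^{-1}$ at the site of $a$ changes $G$ to
$$G'_{xy}=G_{xy}+\tau G_{xa}G_{ay},\qquad\tau=-\frac u{1+uG_{aa}}.\tag{5}$$
Let $\mathcal E'$ be the form of $G'$ with the port $a$ deleted. Then
$$\mathcal E'(f)-\min_{f_a}\mathcal E(f)=\tfrac12\sum_{i,j\ne a}w_iw_j\Big[2\operatorname{Re}(\tau\bar G_{ij}G_{ia}G_{aj})+(|\tau|^2-\kappa_a)T_{ia}T_{aj}\Big](\nabla_{ij}f)^2.\tag{6}$$

*Proof of Theorem 3.* Work on any torus, condition on $W$, and fix any $E\in\mathbb R$ and $\eta>0$. We reveal the $Z_x$ one at a time. Each site has a port of weight $\eta$. An unrevealed site carries $-i\varepsilon$ in place of $\varepsilon Z_x$ and has a second port, of weight $\varepsilon$. Let $G$ be the resulting resolvent at $E+i\eta$. Ward's identity reads $\sum_jw_jT_{aj}=\operatorname{Im}G_{aa}$.

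Revealing $a$ corresponds to $u=v+i\varepsilon$, with $v=\varepsilon Z_a$. Ward's identity gives $\operatorname{Im}(1/G_{aa})\le-\varepsilon-\eta$. So $\tau$ is a bounded holomorphic function of $v$ in the lower half-plane, and it vanishes at $-i\varepsilon$. Poisson's formula gives $\mathbb E\tau=0$.

From $\tau=-u(1+\tau G_{aa})$ we obtain
$$\operatorname{Im}\tau-|\tau|^2\operatorname{Im}G_{aa}=-\varepsilon|1+\tau G_{aa}|^2 .$$
Taking expectations gives $\mathbb E|\tau|^2=\varepsilon/(\operatorname{Im}G_{aa}-\varepsilon T_{aa})=\kappa_a$. Thus (6) has mean zero, and $\mathbb E\mathcal E'(f)\le\mathcal E(f)$.

Apply this at every site, to the real and imaginary parts of a function $f$ of the site. With $H_0=\Delta+W$, we get
$$\eta^2\,\mathbb E\|[(H-E-i\eta)^{-1},f]\|_{HS}^2\le(\eta+\varepsilon)^2\|[(H_0-E-i\eta-i\varepsilon)^{-1},f]\|_{HS}^2 .$$
In an eigenbasis of $H$, with eigenvalue differences $e_{jk}$,
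$$\Phi_H(\eta):=\frac{\eta^2}{2\pi}\int\|[(H-E-i\eta)^{-1},f]\|_{HS}^2\,dE=\sum_{j,k}|f_{jk}|^2\frac{\eta\,e_{jk}^2}{e_{jk}^2+4\eta^2}.$$
Since $\sin^2u\le2u^2/(1+u^2)$,
$$\mathbb E\|[e^{-itH},f]\|_{HS}^2\le8t\,\mathbb E\Phi_H(1/t)\le8t\,\Phi_{H_0}(\varepsilon+1/t)\le\frac{2t}\varepsilon\|[\Delta,f]\|_{HS}^2 .$$
Take $f_x=\frac L{2\pi}e^{2\pi ix_1/L}$, so that $\|[\Delta,f]\|_{HS}^2\le2N$. Average over $W$, use translation invariance, and let $L\to\infty$. Fatou's lemma gives $\mathbb E\sum_xx_1^2|e^{-itH}(x,0)|^2\le4t/\varepsilon$. Summing over the coordinates proves the theorem. ∎

For a general law, (6) is only approximately centered. We must also control its fluctuations to get a lower bound.

## 4. The revealing process

We now prove Theorem 4. Fix $\alpha'\in(\alpha,1/4)$ and put
$$n=d\lambda^{-\alpha},\quad q=\lambda^{-\alpha'},\quad \beta=n\lambda q,\quad\theta=\lambda q^3,\quad\delta=\lambda^{1/2}q^2,\quad Y_*=\lambda^2q .$$
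Then $N\le e^n$ and
$$n\ll q,\qquad n\beta\ll\theta,\qquad\beta\ll Y_*^{1/4},\qquad n(\theta+Y_*^{1/4})\ll\delta\ll1.\tag{7}$$
Also set $r=4n$ and $K=2r/c_0-1$.

Condition each $V_x$ on $|V_x|\le\sqrt q$. This changes probabilities by at most $CNe^{-cq}\le e^{-2n}$. The variables remain i.i.d. and uniformly subgaussian, and their first two moments change by $O(e^{-cq})$.

### 4.1 Definition

Reveal each site at an independent exponential time of rate one. Let $A=A_s$ be the set of sites unrevealed at time $s$. Define
$$G=\big(\Delta+\lambda V1_{A^c}-z-\lambda^2\operatorname{diag}(m_x)1_A\big)^{-1},\qquad b_x=G_{xx}-m_x ,$$
where $m_x(0)=m$ and $\dot m_x=Kb_x$ for $x\in A$. Initially $G=M$. When $A$ is empty, $G=(H_\Lambda-z)^{-1}$ exactly.

Every site has a permanent port of weight $\eta/\mu$. Each $a\in A$ also has a temporary port of weight $\lambda^2$, again denoted $a$. Sums over $a$ run over $A$, and sums over $i,j$ run over the current ports.

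Let $\mathcal E$ be the current form and $\mathcal E_0$ the initial one. Let $\mathcal E_0^A(f)$ be the minimum of $\mathcal E_0$ over extensions of $f$ to the deleted ports. Define
$$Y_x=\lambda^2\sum_aT_{xa}^2\quad(x\in\Lambda),\qquad Q=(\lambda^2G_{xy}^2)_{x,y\in A}.$$
The state is *good* if the following hold.

- **(G1)** $|G_{xy}-M_{xy}|\le\theta$ for all $x,y$, and $|m_a-m|\le\theta$ for all $a\in A$.
- **(G2)** $|b_a|\le\lambda q$ for all $a\in A$.
- **(G3)** $Y_x\le Y_*$ for all $x$.
- **(G4)** $\|Q\|\le1-c_0$.
- **(G5)** $(1-\delta)\mathcal E_0^A\le\mathcal E\le(1+\delta)\mathcal E_0^A$.

The initial state is good by Lemma 5. Let $\sigma$ be the minimum of $3n$ and the infimum of the times at which the state is not good.

Between jumps, $\dot G_{xy}=K\lambda^2\sum_ab_aG_{xa}G_{ay}$. When $a$ is revealed, $G$ jumps by (5) with $u=\lambda V_a+\lambda^2m_a$. From now on $\mathbb E$ averages over $V_a$ with the current state fixed. In a good state, $\tau_a=-u+u^2G_{aa}+O(|u|^3)$. Hence
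$$|\tau_a|\le C\lambda(1+|V_a|),\qquad\mathbb E\tau_a=\lambda^2b_a+O(\lambda^3),\qquad\mathbb E\tau_a^2,\ \mathbb E|\tau_a|^2=\lambda^2+O(\lambda^3).\tag{8}$$

If a quantity $X$ jumps by $J_a$ when $a$ is revealed, define its drift and variance rate by
$$\mathcal DX=\dot X+\sum_a\mathbb EJ_a,\qquad\mathcal VX=\sum_a\mathbb EJ_a^*J_a .$$
Then $X-\int\mathcal DX\,ds$, stopped at $\sigma$, is a martingale. In particular, if $\Phi\ge0$ and $\mathcal D\Phi\le B$ in good states, with $B\geq0$, the supermartingale maximal inequality gives
$$\mathbb P\Big(\sup_{s\le\sigma}\Phi_s\ge u\Big)\le(\Phi_0+3nB)/u.\tag{9}$$
The drift of $G$ is
$$U_{xy}:=\mathcal DG_{xy}=\lambda^2\sum_a\beta_aG_{xa}G_{ay},\qquad\beta_a=Kb_a+\lambda^{-2}\mathbb E\tau_a=O(\beta).\tag{10}$$

### 4.2 Three lemmas

The first lemma is the trace-exponential argument of [2].

**Lemma 6.** Let $X$ be a complex symmetric matrix process of size at most $2N$, with $X_0=0$. Suppose that in good states $\|\mathcal DX\|\le B$, $\|\mathcal VX\|\le B^2$ and $\|J_a\|\le B$. Then $\sup_{s\le\sigma}\|X_s\|\le14nB$ except with probability $e^{-5n}$.

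*Proof.* Replace $X$ by its Hermitian dilation $\begin{pmatrix}0&X\\X^*&0\end{pmatrix}$. The hypotheses persist because $J_aJ_a^*=\overline{J_a^*J_a}$. Rescale so that $B=1$. By Golden–Thompson,
$$\operatorname{tr}e^{X+J_a}\le\operatorname{tr}\big[e^X(1+J_a+J_a^2)\big].$$
Hence $\mathcal D\operatorname{tr}e^X\le2\operatorname{tr}e^X$, so $e^{-2s}\operatorname{tr}e^{X_s}$, stopped at $\sigma$, is a supermartingale. The failure probability is at most $4Ne^{6n-14n}$. ∎

Next we compute the resistance form of the initial network. A *neutral charge* is a function $y$ on ports with sum zero. Let $\bar y_x$ be its total at the site $x$, and set $\mathcal R(y)=\sup_f\{2\langle y,f\rangle-\mathcal E_0(f)\}$. Extend $\mathcal R$ to complex charges as a Hermitian form. Write $T^0_{xy}=|M_{xy}|^2$.

**Lemma 7.** There is a real convolution matrix $\Theta\ge0$, with $R:=\Theta_{00}\lesssim\lambda^2n$, such that
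$$\mathcal R(y)=\sum_i\frac{|y_i|^2}{w_i}+\langle\bar y,T^0\bar y\rangle+\langle\bar y,\Theta\bar y\rangle\le2\sum_i\frac{|y_i|^2}{w_i}+\langle\bar y,\Theta\bar y\rangle .$$
Moreover $\langle\bar y,\Theta\bar y\rangle\le R\|y\|_1^2$.

*Proof.* Initially the weights at each site sum to $\bar w$, and $\sum_jw_jT^0_{ij}=1$. The maximizer therefore solves $w_if_i-w_i\sum_jT^0_{ij}w_jf_j=y_i$. One solution is $f=y/w+T^0(1-\bar wT^0)^{-1}\bar y$. This gives the identity, where $\Theta$ has multiplier $\phi^2/(\bar w(1-\phi))$ for $k\ne0$ and zero at $k=0$.

The first inequality follows from $\|T^0\|\le1/\bar w$ and Cauchy–Schwarz at each site. The second follows from $|\Theta_{xy}|\le R$. Finally, Lemma 5 and Parseval's identity give
$$R\le\frac C{N\bar w}\sum_{k\ne0}\Big(\phi(k)^2+\frac{\gamma^2}{|k|^2}\Big)\le C\lambda^2\big(\|M_{0\cdot}\|_4^4+\log L\big).\qquad∎$$

For functions on the current ports, put $\|h\|_w^2=\sum_jw_j|h_j|^2$ and $(\mathsf Gh)_x=\sum_jG_{xj}w_jh_j$. Functions on $A$ are extended by zero to the permanent ports.

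**Lemma 8.** In a good state, $|G_{xy}|\lesssim1$, and:

(a) $\sum_jw_jT_{xj}=1+O(\theta)$.

(b) $\|\mathsf Gh\|_\infty+\|\mathsf Gh\|_w\le C\|h\|_w$. In particular, $\|U_{x\cdot}\|_\infty+\|U_{x\cdot}\|_w\le C\beta$.

(c) $\lambda^2\sum_aT_{xa}|u_a|^2\le Y_*^{1/2}\|u\|_\infty\|u\|_w$ for every $u$.

(d) $\lambda^2\sum_a\big|\sum_{i,j}w_iw_jF_{ij}G_{ia}G_{aj}\big|^2\le C\sum_{i,j}w_iw_j|F_{ij}|^2$ for every matrix $F$.

*Proof.* The entry bound follows from (G1) and Lemma 5(a). Write $G^{-1}=S-i\Gamma$, with $S$ real symmetric and $\Gamma$ diagonal. By (G1), $\Gamma_x$ is $\mu(1+O(\theta))$ times the total weight at $x$. Ward's identity $\sum_y\Gamma_yT_{xy}=\operatorname{Im}G_{xx}$ gives (a).

For (b), use (a), Cauchy–Schwarz and
$$\|\Gamma^{1/2}G\Gamma^{1/2}\|=\|(\Gamma^{-1/2}S\Gamma^{-1/2}-i)^{-1}\|\le1 .$$
The bound on $U$ is the case $h_a=\beta_aG_{xa}$. Part (c) is Cauchy–Schwarz and (G3).

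For (d), take $v\in\mathbb C^A$. The matrix $(\sum_a\lambda v_aw_i^{1/2}G_{ia}G_{aj}w_j^{1/2})_{ij}$ is the product of $(w_i^{1/2}G_{ia}\lambda)_{ia}$ and $(v_aG_{aj}w_j^{1/2})_{aj}$. The first factor has operator norm at most $C$ by (b). The second has Hilbert–Schmidt norm at most $C\|v\|_2$ by (a). Now (d) follows by duality. ∎

## 5. The state stays good

We show that each of (G1)–(G5) holds with a strictly better bound on the closed interval $[0,\sigma]$, except with probability $e^{-2n}$. All drifts and jumps below are computed from a good state.

### Step 1: the entries

Apply Lemma 6 to the scalar $G_{xy}-M_{xy}$. Its drift is $U_{xy}=O(\beta)$. Its variance rate is at most $C\lambda^2\sum_aT_{xa}T_{ay}\le CY_*$, and its jumps are $\lesssim\lambda\sqrt q$. So we may take $B=C\beta$.

A union bound gives $|G_{xy}-M_{xy}|\le Cn\beta\ll\theta$ for all $x,y$. Also $|m_a-m|\le3nK\lambda q\ll\theta$. This improves (G1).

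### Step 2: the diagonal mismatch

For $x\in A$, the drift of $b_x$, excluding the deletion of $x$ itself, is
$$-Kb_x+(K+1)(Qb)_x+O(\lambda),$$
by (8) and Lemma 8(a). The same lemma gives $\|Q\|_{\infty\to\infty}\le1+C\theta$. Since $r\theta\ll1$, Riesz–Thorin interpolation with (G4) gives
$$\|Q\|_{r\to r}\le(1-c_0)^{2/r}(1+C\theta)\le1-c_0/r .$$
By our choice of $K$, it follows that $-K+(K+1)\|Q\|_{r\to r}\le-1$.

Let $\Phi=\sum_{x\in A}|b_x|^r$, $b_*=\lambda q/6$ and $\tilde b_x=\max(|b_x|,b_*)$. For a jump $j=\tau_aG_{xa}^2$ of $b_x$, Taylor's theorem gives
$$|b_x+j|^r\le|b_x|^r+r|b_x|^{r-2}\operatorname{Re}(\bar b_xj)+r^2|j|^2\tilde b_x^{r-2}e^{r|j|/b_*}.$$
Since $n\ll q$, we have $r|j|/b_*\le1+|V_a|$. Hence $\sum_a\mathbb E|j|^2e^{r|j|/b_*}\le CY_*$. Deleting a term only decreases $\Phi$, so Hölder's inequality yields
$$\mathcal D\Phi\le-r\Phi+Cr\sum_{x\in A}\big(\lambda\tilde b_x^{r-1}+rY_*\tilde b_x^{r-2}\big)\le-r\Phi+r\sum_{x\in A}\tilde b_x^r\le rNb_*^r .$$
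Here we used $\lambda\ll b_*$ and $rY_*\ll b_*^2$.

Since $\Phi_0=0$, (9) gives $\max_a|b_a|\le3b_*=\lambda q/2$, except with probability $3nrN3^{-r}\le e^{-2n}$. This improves (G2).

### Step 3: the fourth moments

Fix $x$, and write $Y=Y_x$ and $h_y=G_{xy}$. We first deduce from (G5) that
$$Z:=\lambda^4\sum_{a,y\in A}T_{xa}T_{ay}T_{yx}\ll Y_*.\tag{11}$$

Let $f_a=T_{xa}$ on the temporary ports and $f=0$ on the permanent ones. By Lemma 8(a), $\mathcal E(f)=(1+O(\theta))Y-Z$.

Place the charge $\lambda^2T_{xa}$ at each temporary port, and neutralize it uniformly on the permanent ports. The resulting charge $y$ satisfies
$$\langle y,f\rangle=Y,\qquad\|y\|_1\le4,\qquad\|\bar y\|_2\le\lambda\sqrt Y,\qquad\sum_i\frac{y_i^2}{w_i}\le Y+\frac C{N\eta}.$$
Also $\langle\bar y,T^0\bar y\rangle\le\|\bar y\|_1\|M_{0\cdot}\|_4^2\|\bar y\|_2\lesssim\lambda^2\sqrt q$. Lemma 7 and (2) therefore give $\mathcal R(y)\le Y+\lambda^cY_*$.

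Since $y$ vanishes on the deleted ports, $\mathcal E_0^A(f)\ge2Y-\mathcal R(y)$. By (G5), $\mathcal E(f)\ge(1-\delta)(Y-\lambda^cY_*)$. This proves (11).

The jump of $Y$ when $a$ is revealed is
$$J_a=\lambda^2\sum_{y\in A}\big(|h_y+\tau_ah_aG_{ay}|^4-|h_y|^4\big)-\lambda^2|h_a|^4|1+\tau_aG_{aa}|^4 .$$
Expand the sum in powers of $\tau_a$. The contributions to $\mathcal DY$ are as follows.

- The linear terms, together with $\dot Y$, give $4\lambda^2\operatorname{Re}\sum_{y\in A}|h_y|^2\bar h_yU_{xy}$. This is at most $C\beta Y_*^{3/4}\ll Y_*$, by Hölder and Lemma 8(b).
- The quadratic terms give at most $7Z\ll Y_*$.
- The cubic and quartic terms give $\lesssim\lambda^3Y_*\sum_aT_{xa}\ll Y_*$, by Hölder.
- The last term of $J_a$ gives $-(1+O(\lambda))Y$.

Thus $\mathcal DY\le-Y+\lambda^cY_*$.

For the fluctuations, put $u=\mathsf G(1_A|h|^2\bar h)$. Hölder's inequality gives $\|u\|_\infty\le Y_*$ and
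$$|J_a-4\operatorname{Re}(\tau_ah_au_a)|\lesssim|\tau_a|^2T_{xa}Y_*+\lambda^2T_{xa}^2 .$$
Hence $|J_a|\ll Y_*/n$. This remainder contributes $\lesssim\lambda^2Y_*\ll Y_*^2/n$ to $\mathcal VY$.

For the linear term, split $u=u'+u''$ according to whether $|h_y|\le2\theta$ or not. We have $\|u'\|_\infty\le Y_*$, and $\|u'\|_w\le C\theta Y_*^{1/2}$ by Lemma 8(b). Where $|h_y|>2\theta$ we have $|h_y|\le2|M_{xy}|$. So Hölder and Lemma 5(a) give $\|u''\|_\infty\lesssim\lambda^{3/2}Y_*^{1/4}=q^{-3/4}Y_*$. By Lemma 8(c) for $u'$ and Lemma 8(a) for $u''$,
$$\lambda^2\sum_aT_{xa}|u_a|^2\lesssim(\theta+q^{-3/2})Y_*^2\ll Y_*^2/n .$$
Thus $\mathcal VY\ll Y_*^2/n$.

With $\nu=20n/Y_*$, these bounds give
$$\mathcal De^{\nu Y}\le\nu e^{\nu Y}(Y_*/4-Y)\le5ne^{5n}.$$
Initially $Y\ll Y_*$. By (9), $Y\le Y_*/2$ on $[0,\sigma]$ except with probability $(1+15n^2)e^{-5n}$. A union bound over $x$ improves (G3).

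### Step 4: the entrywise square

Let $\Pi_a$ be the projection onto $A\setminus\{a\}$, and put $(W_a)_{xy}=\lambda^2G_{xy}G_{xa}G_{ay}$ for $x,y\in A$. By (5), the matrix $Q'$ after revealing $a$ is
$$Q'=\Pi_a\Big(Q+\frac{Q_{\cdot a}Q_{a\cdot}}{1-Q_{aa}}\Big)\Pi_a+J_a,$$
where
$$J_a=\Pi_a\Big[2\tau_aW_a+\Big(\frac{\tau_a^2}{\lambda^2}-\frac1{1-Q_{aa}}\Big)Q_{\cdot a}Q_{a\cdot}\Big]\Pi_a .$$
Let $X$ be the $N\times N$ process that starts at zero, has $\dot X=\dot Q$, and jumps by $J_a$. All increments are extended by zero.

Every $h\in\mathbb C^A$ has an extension $\tilde h$ to $\Lambda$ such that $(1-Q_0-X)\tilde h$ equals $(1-Q)h$ on $A$ and vanishes off $A$. This follows by induction over the jumps. Increments of $X$ involve only surviving coordinates, and at a jump we first extend $h$ to $a$ by solving $((1-Q)h)_a=0$. Therefore
$$\|Qh\|^2+\|\tilde h1_{A^c}\|^2\le\|Q_0+X\|^2\big(\|h\|^2+\|\tilde h1_{A^c}\|^2\big).$$
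So $\|Q\|\le\|Q_0+X\|$ whenever the right side is at most $1$. Since $\|Q_0\|\le1-2c_0$, it suffices to prove $\|X\|\ll1$.

*Drift.* By (8), for $x,y\in A$,
$$|(\mathcal DX)_{xy}|\le2\lambda^2|G_{xy}U_{xy}|+C\lambda^2|Q_{xy}|+C\lambda\sum_a|Q_{xa}Q_{ay}| .$$
The row and column sums are $O(\beta)$ by Lemma 8(a,b), so $\|\mathcal DX\|\le C\beta$.

*Jumps.* Lemma 8(b) gives $\|W_a\|\lesssim1$, and $\|Q_{\cdot a}\|^2\le\lambda^2Y_*$. Hence $\|J_a\|\lesssim\lambda\sqrt q$.

*Variance.* We have $(W_ah)_x=G_{xa}(\mathsf G(G_{x\cdot}h))_a$. By Lemma 8(a–c),
$$\lambda^2\sum_a\|W_ah\|^2\le CY_*^{1/2}\sum_{x,y\in A}\lambda^2T_{xy}|h_y|^2\le CY_*^{1/2}\|h\|^2 .$$
Deleting the coordinate $h_a$ adds $\lesssim\lambda^2\|h\|^2$. The rank-one terms add at most $C\lambda^2Y_*(\|Qh\|^2+\|h\|^2)$. Thus $\|\mathcal VX\|\le CY_*^{1/2}$.

Lemma 6 gives $\|X\|\le CnY_*^{1/4}\ll1$. This improves (G4).

### Step 5: the network

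Let $\mathcal H$ be the space of real functions on the original $2N$ ports, modulo constants, with inner product $\mathcal E_0$. We regard every form on the current ports as an operator on $\mathcal H$. By (G5), $0\le\mathcal E\le2$. If a bilinear form satisfies $B(f,h)=\sum_iy_if_i$ for all $f$, then $\|Bh\|^2=\mathcal R(y)$.

Let $X$ start at zero, satisfy $\dot X=\dot{\mathcal E}$, and jump by the form $J_a$ in (6). Each increment depends only on values at surviving ports, so it can be taken outside a minimum over deleted ports. Induction over the jumps gives the exact identity
$$\mathcal E(f)=\min\{(\mathcal E_0+X)(\tilde f):\tilde f\text{ extends }f\}.\tag{12}$$
It therefore suffices to prove $\|X\|\ll\delta$.

Define three forms, with sums over all current ports:
$$\begin{aligned}
B_a(f,h)&=\sum_{i,j}w_iw_j\bar G_{ij}G_{ia}G_{aj}\,\nabla_{ij}f\,\nabla_{ij}h,\\
C_a(f,h)&=\tfrac12\sum_{i,j}w_iw_jT_{ia}T_{aj}\,\nabla_{ij}f\,\nabla_{ij}h,\\
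S_a(f,h)&=\lambda^2\sum_jw_jT_{aj}\,\nabla_{aj}f\,\nabla_{aj}h .
\end{aligned}$$
Then (6) reads
$$J_a=\operatorname{Re}\big[\tau_a(B_a-2G_{aa}S_a)\big]+(|\tau_a|^2-\kappa_a)(C_a-T_{aa}S_a).\tag{13}$$
By Lemma 8(a) and the definitions,
$$\kappa_a=\lambda^2(1+O(\theta)),\qquad0\le\lambda^2C_a\le2S_a,\qquad\sum_aS_a\le2\mathcal E\le4.\tag{14}$$

*Jumps.* The charge representing $C_a(\cdot,h)$ is $y_i=w_iT_{ia}\sum_jw_jT_{aj}\nabla_{ij}h$. Cauchy–Schwarz gives $\sum_iy_i^2/w_i+\|y\|_1^2\lesssim C_a(h,h)$. By Lemma 7, $\|C_ah\|^2\lesssim C_a(h,h)$, so $\|C_a\|\lesssim1$.

Also $|B_a(f,h)|\le2\mathcal E(f)^{1/2}C_a(h,h)^{1/2}$, so $\|B_a\|\lesssim1$. Hence $\|J_a\|\lesssim\lambda\sqrt q$.

*Drift.* By (8) and (14), the terms with $C_a$ and $S_a$ contribute $O(\theta)$. Let $\boldsymbol\beta$ be multiplication by $\beta_a$ on temporary ports and by zero on permanent ones. The remaining terms, including $\dot X$, contribute
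$$\operatorname{Re}\sum_a\lambda^2\beta_aB_a(f,f)=\operatorname{Re}\big\langle[f,\mathsf G],[f,\mathsf G\boldsymbol\beta\mathsf G]\big\rangle_{HS},$$
where the Hilbert–Schmidt product is taken on $\ell^2(w)$. Now
$$[f,\mathsf G\boldsymbol\beta\mathsf G]=[f,\mathsf G]\boldsymbol\beta\mathsf G+\mathsf G\boldsymbol\beta[f,\mathsf G],\qquad\|[f,\mathsf G]\|_{HS}^2=2\mathcal E(f).$$
By Lemma 8(b), this contribution is at most $C\beta\,\mathcal E(f)$ in absolute value. Thus $\|\mathcal DX\|\le C\theta$.

*Variance.* By (14) and $\|C_a\|\lesssim1$, the terms with $C_a$ and $S_a$ contribute $\lesssim\lambda^2$. The charge representing $B_a(\cdot,h)$ is
$$y^a_i=2w_iG_{ia}(\mathsf Gv^i)_a,\qquad v^i_j=\bar G_{ij}\nabla_{ij}h .$$
We bound the two terms in the upper bound of Lemma 7. For the first, Lemma 8(b,c) gives
$$\lambda^2\sum_a\sum_i\frac{|y_i^a|^2}{w_i}\le CY_*^{1/2}\sum_iw_i\|v^i\|_w^2\le CY_*^{1/2}\mathcal E(h).$$
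For the second, let $g_l$ be the columns of $\Theta^{1/2}$, viewed as functions on ports. They satisfy $\sum_l(\nabla_{ij}g_l)^2\le4R$, and $\langle\bar y^a,\Theta\bar y^a\rangle=\sum_l|B_a(g_l,h)|^2$. By Lemma 8(d),
$$\lambda^2\sum_{a,l}|B_a(g_l,h)|^2\le C\sum_{i,j}w_iw_jT_{ij}(\nabla_{ij}h)^2\sum_l(\nabla_{ij}g_l)^2\le CR\,\mathcal E(h).$$
Since $R\ll Y_*^{1/2}$, we obtain $\|\mathcal VX\|\le CY_*^{1/2}$.

Lemma 6 and (7) give $\|X\|\le Cn(\theta+Y_*^{1/4})\ll\delta$. By (12), this improves (G5).

### End of the proof of Theorem 4

Except with probability $Ce^{-2n}$, all five conditions hold with strictly better bounds on $[0,\sigma]$. The process is right-continuous and has finitely many jumps, so $\sigma=3n$. Moreover $A_{3n}$ is empty except with probability $Ne^{-3n}\le e^{-2n}$.

On the remaining event, the final state is good and $G=(H_\Lambda-z)^{-1}$. Condition (G1) is the entrywise estimate. The form $\mathcal E_0^\emptyset$ is dual to the restriction of $\mathcal R$ to charges on the permanent ports. By Lemma 7, this restriction has multiplier
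$$\frac\mu\eta+\frac{\phi}{\bar w(1-\phi)}=\frac\mu{\eta\,\ell}.$$
Hence $\mathcal E_0^\emptyset(f)=(\eta/\mu)\langle f,\ell f\rangle$, and (G5) gives (3) for real $f$. Splitting into real and imaginary parts gives the general case. ∎

## 6. Proofs of Theorems 1 and 2

Fix $\alpha<\alpha_1<\alpha_2<1/4$. We apply Theorem 4 with exponent $\alpha_2$.

### Proof of Theorem 2

A normalized eigenfunction with eigenvalue within $\eta$ of $E$ satisfies
$$|\psi(x)|^2\le2\eta\operatorname{Im}G_{xx}(E+i\eta).\tag{15}$$

For (a), take $\eta=\lambda^{-2}/N$ and apply Theorem 4 on an $\eta$-net of $I$. The total failure probability is at most $CN\exp(-\lambda^{-\alpha_2})$. Now use (15).

For (b), take $\eta=\exp(-\lambda^{-\alpha_1})$ and $L=\lfloor\exp(\lambda^{-\alpha_2})\rfloor$, and again use an $\eta$-net. By the resolvent identity and Combes–Thomas, the diagonal entries on the torus and on $\mathbb Z^d$ differ by $o(1)$ for $|x|\le L/4$. So (15) gives $|\psi(x)|^2\le C\eta$ there. Summing over $|x|\le\exp(\lambda^{-\alpha})$ proves (b). ∎

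### Proof of Theorem 1

Take $L=\lfloor\exp(\lambda^{-\alpha_2})\rfloor$, which exceeds every fixed power of $t$ and $1/\eta$. If $\eta$ and $|k|$ are $o(\lambda^2)$, Lemma 5(b) gives
$$\ell(k)=(1+o(1))\frac{D(E)|k|^2}{2\lambda^2\eta+D(E)|k|^2}.\tag{16}$$
On the torus define
$$\ell_x(k)=\frac\eta\mu\sum_y|G_{xy}|^2\big(1-e^{ik\cdot(y-x)}\big).$$
Its law does not depend on $x$.

**Part (b).** Take $k=(2\pi/L,0,\dots,0)$ and $f=e^{ik\cdot x}$. On the event of Theorem 4, (3) gives
$$N^{-1}\sum_x\operatorname{Re}\ell_x(k)=(1+o(1))\ell(k).$$
By Combes–Thomas, for every potential, $2\eta\mu|k|^{-2}\operatorname{Re}\ell_0(k)$ is at most $\eta^{-C}$. It also differs by $o(1)$ from $\eta^2\sum_xx_1^2|G_{0x}|^2$ computed on $\mathbb Z^d$. The exceptional event thus contributes $o(1)$ to the expectation, and (16) proves (b).

**Part (a).** Fix $\xi\in\mathbb R^d$, and let $k$ be a point of the dual torus nearest to $\lambda\xi/\sqrt t$. Let $P$ be multiplication by $e^{ik\cdot x}$, and set
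$$P(s)=e^{istH_\Lambda}Pe^{-istH_\Lambda},\qquad\chi(s)=P(s)_{00},\qquad\chi_\infty(s)=\int\rho(E)e^{-sD(E)|\xi|^2}dE .$$
We show that $\chi(1)\to\chi_\infty(1)$ in $L^1$.

*Time averages.* For $\nu>0$ and $\eta=\nu/(2t)$, Plancherel's theorem gives
$$\nu\int_0^\infty e^{-\nu s}\chi(s)\,ds=\int_{\mathbb R}g_k(E)\,dE,\qquad g_k(E)=\frac\eta\pi\sum_xe^{ik\cdot x}|G_{0x}|^2 .$$
Fix $E\in\mathcal B$. The operators defined by the two forms in (3) differ by $O(\lambda^c)$ in norm. Applying them to $e^{ik\cdot x}$ gives $N^{-1}\sum_x|\ell_x(k)-\ell(k)|^2\ll1$. Hence $\ell_0(k)-\ell(k)\to0$ in probability. Together with (16) and $g_0=\operatorname{Im}G_{00}/\pi\to\rho$, this gives
$$g_k(E)\longrightarrow\rho(E)\frac\nu{\nu+D(E)|\xi|^2}\quad\text{in probability.}$$

Since $\int g_0\,dE=1=\int\rho\,dE$, Scheffé's lemma gives $\mathbb E\int|g_0-\rho|\,dE\to0$. As $|g_k|\le g_0$, the convergence of $g_k$ also holds in $L^1(d\mathbb P\,dE)$. So the Laplace transforms of $\chi$ converge in $L^1(\mathbb P)$ to those of $\chi_\infty$.

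Exponentials span a dense subspace of $L^1(\mathbb R_+)$, and $|\chi|\le1$. Therefore the average of $\chi$ over any fixed interval converges in $L^1(\mathbb P)$ to that of $\chi_\infty$.

*Removing the average.* Translations multiply $P$ by a phase. Translation invariance of the law and unitary invariance of the Hilbert–Schmidt norm give
$$\mathbb E|\chi(1+s)-\chi(1)|^2\le\frac1N\mathbb E\|P(1+s)-P(1)\|_{HS}^2=\frac1N\mathbb E\|P(s)-P\|_{HS}^2=2-2\operatorname{Re}\mathbb E\chi(s).$$
Average over $s\in[0,h]$, let $\lambda\to0$, and then let $h\to0$. Since $\chi_\infty$ is continuous and $\chi_\infty(0)=1$, we obtain $\chi(1)\to\chi_\infty(1)$ in $L^1$.

*Returning to $\mathbb Z^d$.* For every real potential, Grönwall's inequality gives $\sum_xe^{|x|}|e^{-itH}(x,0)|^2\le e^{Ct}$. Since $L/t\to\infty$, Duhamel's formula lets us replace the torus by $\mathbb Z^d$ with error $o(1)$. The same bound lets us replace $k$ by $\lambda\xi/\sqrt t$.

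Thus the characteristic function of the rescaled position distribution converges in $L^1(\mathbb P)$, for every $\xi$, to that of the stated Gaussian mixture. Fourier inversion proves (a) for Schwartz $F$. The limit is a probability measure, so (a) extends to all bounded continuous $F$. ∎
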